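# Near-Exact Shortest Paths and Distance Sketches in O(log log log n) Massively Parallel Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute (1+ε)-approximate single-source distances in weighted undirected graphs in O(log log log n) deterministic MPC rounds. The algorithm uses O(n) words per machine and O(m+n^{1+ρ}) words in total, for any constants ε, ρ > 0. Previously this accuracy required polylogarithmically many rounds, and the fastest constant-factor approximation with this memory took O(log log n) rounds.

The algorithm builds a hopset with constant hopbound. For constant k, this also gives distance sketches of stretch (1+ε)(2k−1) and size Õ(n^{1/k}) in O(log log log n) rounds. With strongly sublinear memory per machine we need O(log n) rounds, which is optimal under the one-versus-two-cycles conjecture. In the Congested Clique, we improve the all-pairs approximation achievable in O(log log log n) rounds from 2401+ε to 3+ε, and to 2+ε for unweighted graphs.

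## 1. Introduction

Let G be an undirected graph on a set V of n vertices, with m edges and positive integer weights bounded by poly(n). Write d_G for distance, and d_G^h for the least length of a walk with at most h edges.

A **(β,ε)-hopset** is a set H of weighted edges such that

$$d_G\le d^{\beta}_{G\cup H}\le(1+\varepsilon)d_G .$$

**Distance sketches** of stretch α assign a label to each vertex, so that the labels of u and v alone determine a value between d_G(u,v) and α·d_G(u,v).

In the MPC model, machines communicate in synchronous rounds. In each round a machine sends and receives at most as many O(log n)-bit words as fit in its memory. For a constant γ ∈ (0,1), we consider three regimes:

- **Linear:** every machine has O(n) words.
- **Heterogeneous:** one machine has Õ(n) words and the others have O(n^γ).
- **Sublinear:** every machine has O(n^γ) words.

In the **Congested Clique**, each vertex is a processor that knows its incident edges, and every pair exchanges one word per round. We write SSSP and APSP for computing single-source and all-pairs distances.

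### Previous results

Dinitz and Nazari [7] asked how quickly these models can preprocess a weighted graph so that distance queries become almost free. Their approach is to build a hopset and then Thorup–Zwick sketches [20]. The best results known to us are as follows, for constant ε, ρ and k.

| Model | Result | Rounds |
|---|---|---|
| Sublinear | Weighted sketches of stretch (1+ε)(2k−1), with Õ(n^{1/k}) overhead in total memory [7] | (log n)^{O(k)} |
| Sublinear | Weighted (1+ε)-SSSP, total memory Õ(m) [1, 19] | polylog n |
| Sublinear | APSP, total memory O(n^{3−γ/2}) [16] | O(log n) |
| Heterogeneous | Unweighted (1+ε)-SSSP, and oracles of stretch (1+ε)(2k−1) [9, 6] | poly(log log n) |
| Heterogeneous | Weighted SSSP oracle of stretch O(1/γ²), total memory Õ(m+n^{1+γ}) [5] | O((log log n)²) |
| Õ(n) per machine | Weighted SSSP oracle of stretch O(1/ρ²), total memory Õ(m+n^{1+ρ}) [5] | O(log log n) |
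| Linear | Weighted oracle of stretch O(log n) [8, 6] | O(1) |
| Clique | Weighted (1+ε)-SSSP and (3+ε)-APSP [3] | O(log² n) |
| Clique | Unweighted (1+ε)-SSSP and (2+ε)-APSP [10] | poly(log log n) |
| Clique | Weighted (7⁴+ε)-APSP [2] | O(log log log n) |

In particular, we know of no earlier o(log n)-round algorithm for weighted (1+ε)-SSSP in any of these models.

### New results

Fix constants ε, ρ, γ ∈ (0,1). Hidden constants may depend on them.

**Theorem 1 (hopsets).** There is a constant β for which a (β,ε)-hopset with O(n^{1+ρ}) edges can be computed within the following bounds.

| Regime | Rounds | Total memory | Guarantee |
|---|---|---|---|
| Linear | O(log log log n) | O(m+n^{1+ρ}) | deterministic |
| Heterogeneous | O(log log n) | O((m+n)n^ρ) | with high probability |
| Sublinear | O(log n) | O((m+n)n^ρ) | deterministic |

**Theorem 2 (shortest paths and sketches).** In each regime, after the preprocessing of Theorem 1:

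1. (1+ε)-SSSP from any source takes O(1) deterministic rounds, with the same memory.
2. For 2 ≤ k ≤ log n, sketches of stretch (1+ε)(2k−1) and size O(k n^{1/k} log n) can be built with high probability in O(k) rounds. This uses total memory Õ((m+n^{1+ρ})n^{1/k}). In the linear regime, Õ(m+n^{1+ρ}+n^{1+2/k}) also suffices.

**Theorem 3 (Congested Clique).** The following can be computed in O(log log log n) rounds:

1. weighted (1+ε)-approximate distances from O(√n) sources, deterministically;
2. weighted (3+ε)-APSP, with high probability;
3. unweighted (2+ε)-APSP, with high probability.

Given any O(1)-approximation of APSP, all three take O(1) rounds.

Bui et al. [2] asked whether their round bound can be achieved in MPC with small total memory. Theorems 1 and 2 achieve it with O(m) total memory whenever m ≥ n^{1+Ω(1)}. They also asked whether any constant approximation can be improved, as a black box, to a small constant such as 2 or 3. Theorem 3 answers this with 3+ε.

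The sublinear bound is conditionally optimal. The one-versus-two-cycles conjecture says that distinguishing one n-cycle from two (n/2)-cycles takes Ω(log n) rounds in this regime, with polynomial total memory. Any finite SSSP approximation distinguishes them. Hence so does a hopset with constant hopbound, and so do sketches that fit on a machine.

### Approach and credit

Earlier distributed hopset constructions [11, 3, 9] process the distance scales one after another. Our main step removes this loop. It reduces hopset construction to O(1) instances of a relaxed nearest-neighbor problem, whose solution we call a *table*. A table locates nearby landmarks only up to a constant factor, yet this is enough for a (1+ε)-approximation. The hierarchy of landmarks is modeled on Thorup–Zwick hopsets [12, 17].

To compute tables, we adapt the method of Bui et al. [2] that turns an a-approximation into an O(√a)-approximation. Their hop bound contains the logarithm of the weighted diameter, and tables avoid that factor. We also implement the method with small total memory. Other borrowed ideas are credited where they are used.

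## 2. Tools

We assume n is sufficiently large. Auxiliary graphs have vertex sets contained in V and positive, polynomially bounded integer weights. We discard loops and keep only the lightest of parallel edges. The number of edges of X is |X|.

Sorting, prefix sums and broadcasting within sorted groups take O(1) deterministic rounds and linear total memory in every regime [14, 15]. So we can group records by key and keep the smallest s in each group.

We can also *join* two sets of records, listing all pairs with equal keys, in O(1) rounds and memory linear in the input plus output. Prefix sums allocate the output slots, and each slot fetches its two records by sorting and broadcasting. All copying of data below is done by joins.

We use two results from the literature.

**Fact A (hitting sets [6]).** Suppose we are given at most |U| subsets of U, each of size s. Suppose s is at most the local memory and |U| is polynomial in it. Then a set of size O(|U|/s^{0.99}) that meets all the subsets can be found deterministically in O(1) rounds and linear total memory.

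We use this only with s → ∞, so the hitting set has size at most |U|/√s.

**Fact B (spanners).** A t-spanner is a subgraph that preserves distances within a factor t. For an N-vertex weighted graph and an integer τ ≥ 1, an O(τ)-spanner can be computed in O(1) rounds:

- deterministically, with O(N^{1+1/τ}) edges, using O(N) words per machine and linear total memory [6];
- with high probability, with Õ(N^{1+1/τ}) edges, in the heterogeneous regime with near-linear total memory [8, 13].

In the linear regime we therefore get spanners with O(n) edges and stretch O(log n). If the graph has at most n/g vertices, where 2 ≤ g ≤ √n, the stretch improves to O(log n/log g). To see this, pad to N = ⌈n/g⌉ vertices, take τ = ⌈log n/log g⌉, and let each machine simulate several smaller ones.

### Filtered products

Matrices have nonnegative integer or infinite entries, and only finite entries are stored. All products are min-plus:

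$$(AB)(v,u)=\min_x\,\bigl(A(v,x)+B(x,u)\bigr).$$

A square matrix is *proper* if its diagonal is zero and its other entries are positive. The weight matrix W_X of a graph X is proper, and W_X^h = d_X^h.

Let [A]_s keep the s smallest finite entries in each row of A, with ties broken by column index. Filtering of this kind is used in [3, 2].

**Lemma 4.**

(a) [AB]_s = [A[B]_s]_s.

(b) If A is proper, then [A^t]_s = [([A]_s)^t]_s.

*Proof.* Filtering a factor can only increase entries of the product. So it suffices to show that each entry (v,u) retained on the left keeps its value.

(a) Suppose the value is attained through x. If B(x,u) is discarded, then s columns precede u in row x of B. They also precede u in row v of AB, a contradiction.

(b) Take an optimal t-step walk from v to u, and suppose one of its steps (x,y) is discarded. Then s columns y′ precede y in row x of A. Each y′ can be reached by following the walk to x, stepping to y′, and then using diagonal entries.

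If y = u, every y′ precedes u in row v of A^t. If y ≠ u, the rest of the original walk has positive length, so A^t(v,y′) < A^t(v,u). In both cases s columns precede u, a contradiction. ∎

**Lemma 5.** Let s, t ≤ n. Each of the following takes O(1) rounds.

(a) Suppose A has at most μ finite entries, where μ ≥ n, and B has at most s per row. Then [AB]_s can be computed with total memory O(μs). In the linear regime, O(μ+ns²) also suffices.

(b) In the linear regime, for proper A, we can compute [A^t]_s from [A]_s with total memory O(n(st)^t).

*Proof.* (a) The first bound is a join followed by sorting.

For the second, split V into s blocks of size at most ⌈n/s⌉. This splits A into s² submatrices. Cut each into chunks of at most n entries, giving at most s²+μ/n chunks.

One machine receives a chunk and the rows of B indexed by the chunk's column block. These rows have at most 2n entries. The machine outputs the filtered product, which also has at most 2n entries. Finally, take the entrywise minimum of all outputs and filter it. This is correct because an entry of [AB]_s survives filtering in a chunk that attains its value.

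(b) We use a variant of the binning in [2]. Split the rows into t blocks of size at most ⌈n/t⌉. For each block and each j ≤ s, form a *bin* holding the j-th entry of every row of [A]_s in that block.

Assign a machine to each of the (st)^t sequences of t bins. It receives at most 2n entries. From each starting vertex, at most one walk follows its sequence of bins, and the machine outputs that walk's endpoints and length. Every t-step walk in [A]_s is found by some machine. Take minima, filter, and apply Lemma 4(b). ∎

Two special cases will be used repeatedly.

**Squaring.** For proper A, Lemmas 4(b) and 5(a) compute [A²]_s from [A]_s in O(1) rounds and memory O(ns²), in every regime.

**Source detection.** Given Z ⊆ V, let D_0(z,z) = 0 for z ∈ Z, with all other entries infinite. Iterate D_{j+1} = [W_X D_j]_s. By Lemma 4(a), row v of D_h lists the s vertices of Z nearest to v under d_X^h, with these distances. It lists fewer only if fewer are reachable. This takes O(h) rounds, and we call s the *width*.

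## 3. From tables to hopsets

Let X be a graph and let s ≥ 2. Define r(v) as the s-th smallest distance from v, counting v itself. If the component of v has fewer than s vertices, put r(v) = ∞. Then r(v) > 0, and

$$r(x)\le d_X(x,y)+r(y).\tag{1}$$

**Definition.** An **s-table** for X is a matrix T ≥ d_X, with at most s finite entries per row, such that:

- **(T1)** T(v,u) = d_X(v,u) whenever d_X(v,u) < r(v)/2.
- **(T2)** If r(v) < ∞, then row v has s finite entries, each at most 2r(v).

Call a row *full* if it has s finite entries. Row v is full exactly when r(v) < ∞.

Suppose Z contains a finite-entry column of every full row. Then each v with a full row has a *pivot* p(v) ∈ Z satisfying

$$q(v):=T(v,p(v))\le 2r(v).$$

Let X⁺ be X with the finite entries of T added as undirected edges.

**Lemma 6.** Let X′ consist of the s lightest edges at each vertex of X, or all its edges if it has fewer. Every s-table for X′ is an s-table for X.

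*Proof.* Let r′ be the radius function of X′, so r′ ≥ r. Consider a shortest path in X from v to u. Either it lies in X′, or it has a first missing edge xy. In the second case x has s retained edges no heavier than xy, so r′(v) ≤ d_X(v,u).

Applying this alternative to the s nearest vertices of v gives r′(v) ≤ r(v). Applying it to any u with d_X(v,u) < r(v) gives d_{X′}(v,u) = d_X(v,u). Since d_{X′} ≥ d_X, all the conditions transfer. ∎

### Steps along a shortest path

Divide a shortest u–v path in X into *steps*, starting from u. At the current vertex x ≠ v:

- If d_X(x,v) < r(x)/2, take a final *short step* to v.
- Otherwise take a *long step* to the first later vertex at distance at least r(x)/2 from x.

By (T1), each step can be traversed at its exact length using at most two edges of X⁺. For a long step, these are a table edge to the penultimate vertex and then an edge of X. A long step of length λ starting at x satisfies

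$$r(x)\le 2\lambda.\tag{2}$$

**Lemma 7 (detours).** Let b ≥ 1 be an integer. Any two connected vertices u, v of X are joined by a walk in X⁺ of length at most (1+8/b)·d_X(u,v). This walk can be cut, at vertices of Z, into pieces of at most 5b edges each.

*Proof.* Group the long steps into consecutive blocks of b, leaving fewer than b ungrouped at the end. In each block choose a step of minimum length λ. At its starting vertex x, insert the detour x → p(x) → x, and cut the walk at p(x).

By (2), the detour costs at most 4r(x) ≤ 8λ. This is at most 8/b times the length of the block, which proves the length bound.

Each piece contains at most 2b steps and two detour edges. More precisely, a piece between two cuts has at most 2b−1 steps, and any other piece has at most one detour edge. So every piece has at most 4b+1 ≤ 5b edges. ∎

### The construction

Set

$$\delta=\tfrac13\min(\rho,\gamma),\quad K=\lceil n^\delta\rceil,\quad \ell=\lfloor 2/\delta\rfloor+1,\quad b=\lceil16\ell/\varepsilon\rceil,\quad h_i=(5b)^i .$$

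Start with U_0 = V and H_0 = ∅. Let X_i be the graph on U_i in which the edge xy has weight d^{h_i}_{G∪H_i}(x,y), whenever this is finite. Thus X_0 = G. The later graphs X_i may be dense, and we never construct them in full.

For i = 0, …, ℓ−1:

1. Compute a K-table T_i for X_i. For i = 0, use G itself. For i > 0, run h_i steps of source detection from U_i in G∪H_i, with width K+1. This finds the K lightest edges at each vertex of X_i, which suffice by Lemma 6.
2. Let H_{i+1} be H_i together with the entries of T_i, as undirected edges.
3. Use Fact A to find U_{i+1} ⊆ U_i that hits the full rows of T_i and has size at most |U_i|/√K. If no row is full, take U_{i+1} = ∅.

Output H = H_ℓ. Weights grow by at most a factor O(n) per level, so they remain polynomial.

**Proposition 8.** H has O(nK) edges and is a (β,ε)-hopset for β = 3(5b)^ℓ.

*Proof.* Level i adds at most |U_i|K edges, which gives the size bound. By induction, T_i ≥ d_{X_i} ≥ d_G, so no distance is shortened. Also |U_ℓ| ≤ n^{1−ℓδ/2} < 1, so U_ℓ is empty.

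Put β_ℓ = 0 and β_i = β_{i+1}+2h_{i+1}. We prove by downward induction on i that

$$d^{\beta_i}_{G\cup H}(u,v)\le(1+8/b)^{\ell-i}\,d_{X_i}(u,v)\qquad\text{for all }u,v\in U_i.\tag{3}$$

For i = ℓ this is vacuous. For i < ℓ and connected u, v, apply Lemma 7 to X_i with Z = U_{i+1}. Each edge of X_i⁺ expands into at most h_i edges of G∪H_{i+1}, with no increase in length. So each piece expands into at most h_{i+1} edges.

If there is only one piece, (3) follows. Otherwise let z and z′ be the first and last cut vertices. Each piece between them has both ends in U_{i+1}, and so is at least as long as the X_{i+1}-distance between its ends. Their total length is therefore at least d_{X_{i+1}}(z,z′).

By induction, we can replace all these middle pieces by a walk of at most β_{i+1} edges, losing a factor of at most (1+8/b)^{ℓ−i−1}. The first and last pieces add at most 2h_{i+1} edges. This proves (3).

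Finally, β_0 ≤ 3(5b)^ℓ and (1+8/b)^ℓ ≤ e^{ε/2} ≤ 1+ε. ∎

Apart from its ℓ = O(1) table computations, the construction takes O(1) rounds.

## 4. Computing tables

An **a-estimate** for X is a matrix M with d_X ≤ M ≤ a·d_X. It need not be symmetric, and we store only its filtered version. We show that an estimate yields a table, and that a table yields a better estimate.

**Lemma 9 (estimate to table).** Let M be an a-estimate with a ≥ 2, and suppose O(s²) words fit on a machine. From X and [M]_s, in O(1) rounds and memory O(|X|+ns²), we can compute a proper matrix A such that [A^h]_s is an s-table for every h ≥ 3a².

*Proof.* Write d = d_X. Let C(v) be the set of columns retained in row v of [M]_s.

If a vertex u connected to v is outside C(v), then s vertices lie within distance M(v,u) ≤ a·d(v,u) of v. Hence C(v) contains every u with d(v,u) < r(v)/a. Moreover, if r(v) < ∞, then row v of [M]_s has s entries, all at most a·r(v).

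Following [2], we search locally inside C(v). Collect the induced subgraph X[C(v)] on one machine by looking up its at most s² vertex pairs. Let J(v,u) be the distance from v to u in this subgraph. If d(v,u) < r(v)/a, a shortest v–u path lies inside C(v). Therefore

$$J(v,u)=d(v,u)\quad\text{whenever }d(v,u)<r(v)/a.\tag{4}$$

Let A be the entrywise minimum of W_X, J and [M]_s. Then A is proper and A^h ≥ d.

Fix v and put R = r(v). If R = ∞, then (4) gives exact distances to the whole component of v, which has fewer than s vertices. So assume R < ∞.

Call x *dense* if r(x) < R/a. By (1), every dense vertex is at distance greater than R−R/a ≥ R/2 from v.

*Claim.* Suppose a shortest v–z path has length at most R and contains no dense vertex, except possibly z. Then A^{h−1}(v,z) = d(v,z).

Let x be a non-dense vertex of the path. By (4), row x of J is exact for all distances below R/a². So either one entry of J reaches z, or one entry of J followed by one edge of X advances at least R/a² along the path. The second case occurs at most a² times. Thus 2a²+1 ≤ h−1 entries suffice, proving the claim.

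For (T1), let d(v,u) < R/2. A shortest v–u path has no dense vertex, so A^h(v,u) is exact. This entry survives filtering because fewer than s vertices lie at distance less than R from v.

For (T2), first suppose that no dense vertex lies within distance R of v. The claim then gives exact entries for the s nearest vertices, all at most R.

Otherwise let z be a nearest dense vertex. The claim gives A^{h−1}(v,z) ≤ R. Row z of [M]_s has s entries, each at most a·r(z) < R. So row v of A^h has s entries that are at most 2R. ∎

The next lemma uses a skeleton graph of the kind found in [1, 2].

**Lemma 10 (table to estimate).** Work in the linear regime, and let s ≤ K with s → ∞. Given X and an s-table T, we can compute [M′]_K for an O(log n/log s)-estimate M′ in O(1) rounds and memory O(|X|+nK).

*Proof.* Find a set Z of size at most n/√s that hits the full rows, and choose pivots.

Build a graph Y on Z. For every edge xy of X⁺, of weight w, whose ends have pivots, add an edge p(x)p(y) of weight q(x)+w+q(y).

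By Fact B, compute a spanner of Y with O(n) edges and stretch α = O(log n/log s). Add each edge v p(v), with weight q(v), and call the resulting graph F. Define

$$M'=\min(T,d_F).$$

Every edge of F is at least as long as the X-distance between its ends, so M′ ≥ d_X.

Let Δ = d_X(u,v) < ∞. If Δ < r(u)/2, then T(u,v) is exact. Otherwise r(u) ≤ 2Δ. By (1), every vertex y of a shortest u–v path then has r(y) ≤ 3Δ, and hence q(y) ≤ 6Δ.

Divide this path into steps. A step of length λ uses at most two edges of X⁺. It therefore maps to a walk in Y whose length is at most λ plus four values of q.

- On a long step, (1) and (2) bound each of these values by 6λ. The image has length at most 25λ.
- On the short step, if there is one, the image has length at most λ+24Δ.

Thus d_Y(p(u),p(v)) ≤ 49Δ, and d_F(u,v) ≤ (49α+12)Δ.

Finally, F has O(n) edges. Copy it to K machines, and let each compute at most ⌈n/K⌉ rows of [d_F]_K. Merge these with T and filter. ∎

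**Proposition 11.** A K-table for X can be computed within the round bounds of Theorem 1. The total memory is O(|X|+nK²), with an extra polylogarithmic factor in the heterogeneous regime. Only that regime uses randomness.

In the linear regime, O(1) rounds suffice if X has at most n/√K vertices, or if [M]_K is given for an O(1)-estimate M.

*Proof.* **Sublinear regime.** Square [W_X]_K a total of ⌈log₂ n⌉ times. The result is [d_X]_K, which is a K-table.

**Heterogeneous regime.** Collect an O(log n)-spanner F with Õ(n) edges on the large machine. There, compute Thorup–Zwick labels for F with parameter ⌈log n⌉ [20].

These labels give each vertex O(log² n) *hubs*, including itself, together with their F-distances. Any two connected vertices u, v have a common hub z with d_F(u,z)+d_F(z,v) = O(log n)·d_F(u,v).

Let B be the matrix of distances from vertices to their hubs. It has Õ(n) entries, so the large machine can send it out. The product M = BBᵀ is an a-estimate for X with a = O(log² n).

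By Lemma 4(a), [M]_K = [B[Bᵀ]_K]_K, which we compute with memory Õ(nK). Now apply Lemma 9 with s = K, and square O(log a) = O(log log n) times.

**Linear regime.** Compute a spanner of X with O(n) edges and stretch a_0 = O(log n). Its distance matrix M is an a_0-estimate. Obtain [M]_K by copying the spanner to K machines, as in Lemma 10.

Suppose we hold [M]_K for an a-estimate, where 2 ≤ a = O(log n). Set

$$t=\lceil\sqrt a\,\rceil,\qquad s=\lfloor n^{\delta/t}\rfloor .$$

Since t = O(√(log n)), we have s → ∞ and log s = Ω((log n)/t). One *phase* does the following.

1. Compute the matrix A of Lemma 9 from [M]_s.
2. Apply Lemma 5(b) six times to obtain [A^{t⁶}]_s. Since t⁶ ≥ 4a², this is an s-table.
3. Apply Lemma 10 to this table.

A phase takes O(1) rounds. Step 2 uses memory O(n(st)^t), and

$$n(st)^t\le n^{1+\delta}\,t^t=n^{1+\delta+o(1)}=O(nK^2).$$

The new estimate has factor O(log n/log s) = O(t). This is at most c√a, for a constant c ≥ 2.

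The recurrence a_{j+1} = c√(a_j) has the solution

$$a_j=c^2\,(a_0/c^2)^{2^{-j}} .$$

So every a_j is O(log n). After O(log log a_0) = O(log log log n) phases, the factor is at most 2c². Lemma 9 with s = K, followed by O(1) squarings, now gives a K-table.

If an O(1)-estimate is given, no phases are needed. The same holds if X has at most n/√K vertices, because the initial spanner can then be taken with constant stretch. ∎

**Proof of Theorem 1.** Combine Propositions 8 and 11. Every graph we store has O(m+nK) edges. By Lemma 5(a), source detection uses memory O((m+nK)K) in general and O(m+nK²) in the linear regime. Since δ ≤ ρ/3, all memory bounds follow. ∎

For i ≥ 1 we have |U_i| ≤ n/√K. So in the linear regime only the table for X_0 = G takes more than O(1) rounds. This gives the following.

**Corollary 12.** In the linear regime, given [M]_K for an O(1)-estimate M of G, the hopset can be built in O(1) rounds.

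## 5. Shortest paths and sketches: proof of Theorem 2

In this section, d^h denotes hop-limited distance in G∪H.

For part 1, run β steps of source detection of width one from the source.

For part 2, we use the Thorup–Zwick hierarchy. As in [9], the hop budget grows with the level.

**Construction.** Let A_0 = V. For 1 ≤ i < k, obtain A_i by keeping each vertex of A_{i−1} independently with probability n^{−1/k}. Let s = ⌈C n^{1/k} ln n⌉ for a large constant C.

For each i < k, the sketch of v contains a *level-i list*. It holds the s vertices of A_i nearest to v under d^{(i+1)β}, with these distances.

The k source detections run in parallel in O(kβ) rounds, and Lemma 5(a) gives both memory bounds.

To answer a query (u,v), return the least sum of stored distances to a vertex appearing in both sketches, or ∞ if there is none. This is never less than d_G(u,v).

**Sampling.** The level-i lists depend only on A_i. For i ≤ k−2, a full level-i list therefore misses A_{i+1} with probability at most n^{−C}. Also |A_{k−1}| has mean n^{1/k}, so by a Chernoff bound it is at most s with high probability. By a union bound, we may assume that every such full list meets A_{i+1} and that |A_{k−1}| ≤ s.

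**Stretch.** Let u and v be connected, and put Δ = d^β(u,v) ≤ (1+ε)d_G(u,v). At stage i we maintain an endpoint z ∈ {u,v} and a vertex w ∈ A_i such that:

- d^{iβ}(z,w) ≤ iΔ, and
- the sketch of z stores w with a value at most iΔ.

At stage 0, take z = w = u.

At stage i, let z′ be the other endpoint. Concatenating walks gives d^{(i+1)β}(z′,w) ≤ (i+1)Δ. If w is in the level-i list of z′, the query returns at most (2i+1)Δ ≤ (2k−1)Δ.

Otherwise that list is full, and all its values are at most (i+1)Δ. In particular |A_i| > s, so i ≤ k−2. The list then contains some w′ ∈ A_{i+1}, and (z′,w′) satisfies the invariant at stage i+1.

The process must stop by stage k−1, which proves the stretch bound. ∎

## 6. The Congested Clique: proof of Theorem 3

Lenzen's routing theorem [18] delivers messages in O(1) deterministic rounds whenever each vertex sends and receives O(n) words. So the Congested Clique simulates linear-regime MPC with total memory O(n²), with constant slowdown.

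Let η be a sufficiently small constant multiple of ε. Build a (β,η)-hopset H by Theorem 1, or by Corollary 12 if an O(1)-approximation is given. We show that everything else takes O(1) rounds.

Part 1 is source detection of width O(√n), which uses memory O(n²).

For parts 2 and 3, let s = ⌈√n⌉ and compute L = [d^β_{G∪H}]_s by source detection. We will use three values of j ≤ s. For each, choose a random set Z_j of size Θ(n log n/j) and announce it to all vertices. With high probability, Z_j hits every full row of [L]_j.

Every estimate below is at least the true distance. For each pair we output the least estimate obtained in either orientation.

### Distances through Z_s

We first approximate, for all u and v,

$$\min_{p\in Z_s}\bigl(d_G(u,p)+d_G(p,v)\bigr)\tag{5}$$

within a factor 1+O(η).

Let z = |Z_s| = Θ(√n log n). Distances to Z_s require β products of an n×n matrix with an n×z matrix. Then (5) is the product of the resulting n×z matrix with its transpose. Each vertex holds its own row of every n-row matrix.

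Round the inputs and outputs of each product up to powers of 1+η/β. The total loss is a factor 1+O(η). Each entry, including 0 and ∞, now has a code of O(log log n) bits.

We use the three-dimensional multiplication scheme of [4]. Split the n²z index triples into O(n) cubes of side σ = ⌈(nz)^{1/3}⌉, and assign O(1) cubes to each vertex. A cube has O(σ²) inputs and outputs. As the holder of its rows, each vertex also sends and receives O(nz/σ) = O(σ²) entries.

Entries travel in runs of up to σ consecutive positions, so they can be packed into words without individual indices. The load per vertex is

$$O(\sigma^2\log\log n)=O(n\log^{2/3}n\,\log\log n)$$

bits, which is O(n) words. Each product therefore takes O(1) rounds.

Now fix a shortest u–v path P of length Δ. For any μ > 0, one of the following holds.

- **(I)** The estimate (5) is at most (1+O(η))(Δ+2μ).
- **(II)** For every x on P, row x of L contains all vertices within distance μ of x.

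Indeed, suppose row x omits such a vertex. Then the row is full and its entries are at most (1+η)μ. It contains some p ∈ Z_s, and the detour from x to p gives (I).

### Weighted graphs

Use (5) and L(u,v) as estimates, and take μ = Δ. Case (I) gives stretch 3+O(η). In case (II), L(u,v) ≤ (1+η)Δ. This proves part 2.

### Unweighted graphs

We split into cases by neighborhood size, in the spirit of [3, 10]. Adjacent pairs know their distance, so let Δ ≥ 2 and take μ = Δ/2. Case (I) gives stretch 2+O(η), so assume (II).

Choose an edge xy of P, with x on the side of u, such that d_G(u,x) and d_G(y,v) are at most Δ/2. Also d_G(x,y) = 1 ≤ Δ/2. By (II), L contains the pairs ux, xy and yv in both directions.

Let i_u be the position of x in row u of L, and let i_v be the position of y in row v. By symmetry assume i_v ≤ i_u. Put j_0 = ⌈n^{1/4}⌉, j_1 = ⌈n^{1/3}⌉ and j_2 = s. The algorithm computes the estimates of both cases below for all pairs.

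**Case i_u ≤ j_0.** The (u,v) entry of

$$[L]_{j_0}\;L\;([L]_{j_0})^{\mathsf T}$$

is at most (1+η)Δ.

To compute this matrix, first form Q = [L]_{j_0}L by a join. It has O(n^{3/4}) entries per row. Split the final output into O(n) tiles, each with O(n^{1/4}) rows and O(n^{3/4}) columns. A tile needs O(n) entries of Q and O(n) entries of [L]_{j_0}, so one machine can compute it.

**Case j < i_u ≤ j′,** where (j,j′) is (j_0,j_1) or (j_1,j_2). Let Π keep, from each full row of [L]_j, one entry whose column is in Z_j. Let p be the column kept in row u. Since i_u > j,

$$L(u,p)\le L(u,x)\le(1+\eta)\Delta/2 .$$

Let N = [L]_{j′}(LLΠ). Since i_v ≤ j′, the walk v, y, x, u, p shows that

$$N(v,p)+L(u,p)\le(1+\eta)\Delta+2L(u,p)\le 2(1+\eta)\Delta .$$

Each u announces its p and L(u,p), so v can evaluate this estimate from its row of N.

It remains to compute N. The product LLΠ takes two joins of size O(n²), and all its finite entries lie in the columns Z_j. Split these columns into groups of at most g = ⌈√j′⌉. Multiply by [L]_{j′} for all groups in parallel, using Lemma 5(a) with width g. Nothing is lost to filtering, since a group has at most g columns.

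Each group needs memory O(nj′). For both choices of (j,j′), the total is

$$O\bigl(n\sqrt{j'}\,|Z_j|\bigr)=O(n^{23/12}\log n)=O(n^2).$$

This proves part 3. ∎

## 7. What remains open

We prove no lower bound in the linear regime or the Congested Clique. Whether O(1) rounds suffice there remains open. By Theorem 3, any constant-round, constant-factor APSP algorithm in the Congested Clique would also give constant-round (1+ε)-SSSP.

Our MPC algorithms use a small polynomial overhead in total memory, except in the linear regime on graphs with n^{1+Ω(1)} edges. We do not know whether the same round bounds are possible with Õ(m) total memory on all graphs.
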